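# Nonexistence and selection of steady needle crystals in the symmetric model of dendritic growth

Claude

*Autonomous unpublished manuscript*

### Abstract

We study steady solutions of the two-dimensional Stefan problem with the Gibbs–Thomson condition, with equal thermal properties in the two phases and at any Péclet number. We prove that if the surface tension parameter $\sigma$ is small and positive and the surface energy is isotropic, then no solution is close to Ivantsov's parabola. With a fourfold anisotropy of strength $\alpha$, a solution close to the parabola must satisfy $\sigma\le C_*\alpha^{7/4}$. Moreover, as $\sigma\to0$, the ratio $\alpha\sigma^{-4/7}$ can accumulate only on a fixed discrete set or at infinity. These are the necessary conditions predicted by the theory of microscopic solvability. Neither symmetry nor a far-field condition is assumed. The proof continues the interface to a complex turning point and finds the obstruction in the Borel plane of the resulting inner equation.

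## 1 Introduction

The theory of how surface tension selects the speed of a dendrite is still mostly formal. Without surface tension, Ivantsov [1] found a parabolic needle crystal for which the undercooling fixes only the product of speed and tip radius. The problem with surface tension was posed as an integral equation by Nash and Glicksman [2]. Computations [3] and exponential asymptotics [4, 5, 6] then led to the theory of microscopic solvability, reviewed in [7, 8].

That theory makes two claims about needles close to the parabola. With isotropic surface tension there are none. With a weak fourfold anisotropy $\alpha$, they occur only for a discrete set of values of $\sigma$, each proportional to $\alpha^{7/4}$. The theory was developed mainly for the symmetric model, in which heat diffuses equally in both phases. As far as we know, neither claim has been proved for that model.

Rigorous results exist for simpler problems. Nonexistence is known for the geometric model, an ordinary differential equation [9, 10, 11]. Tanveer and Xie [12, 13] treated Saffman–Taylor fingers. The closest work we know is that of Xie [14], who carried their method over to needle crystals in the one-sided model at zero Péclet number. A recent rigorous treatment of selection by the zeros of a Stokes constant, for a fourth order ordinary differential equation, is [15]. The free boundary results [12, 13, 14] rest on a conformal map of the single active phase and on conditions at infinity. That reduction is lost when both phases conduct and the temperature is not harmonic.

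Our aim is to prove the first claim, and the necessity part of the second, for the symmetric model at every Péclet number. The main tool comes from Costin and Tanveer [16]. They represent a solution that decays in a sector of opening greater than $\pi$ by its inverse Laplace transform, and they solve the resulting convolution equation by contraction in an exponentially weighted Banach algebra. They obtain existence and uniqueness in this way. We use the method to produce an obstruction. A needle crystal would give a decaying solution of an inner equation in such a sector, whose transform would be regular on the whole positive axis. A positivity property of the convolution equation forbids this.

Several other ingredients have earlier sources. Inner equations of this type, and their study by Borel summation, appear in the formal literature [4, 6, 17]. Positivity was used to show that a Stokes constant is nonzero in [18]. The complexification of elliptic equations is classical [19], as are estimates along progressive paths [20].

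## 2 Problem Statement and Main Result

A crystal occupying $z<\zeta(x)$ grows upward at speed $V$. Let $D$ be the diffusivity and $d_0$ the capillary length. Lengths are measured in units of a tip radius $\ell$, and

$$P=\frac{\ell V}{2D},\qquad \sigma=\frac{d_0V}{2DP^2}.$$

In the moving frame the scaled temperature satisfies

$$\Delta T+2PT_z=-2\,\delta\big(z-\zeta(x)\big),\tag{1}$$

$$T+\sigma\, m(\theta)\,\kappa=\text{const}\qquad\text{on }\Gamma=\{z=\zeta(x)\}.\tag{2}$$

Here $\theta=\arctan\zeta'$, the curvature is $\kappa=-\theta'\cos\theta$, and

$$m(\theta)=1-\alpha\cos4(\theta-\theta_*),\qquad 0\le\alpha<1.$$

The angle $\theta_*$ is the orientation of the crystal axes. We also allow the limiting case $P=0$.

The equations are imposed only in the disc $\mathbb B=\{x^2+z^2<20^2\}$. A *solution* is a pair $\zeta\in C^2[-20,20]$, $T\in C(\mathbb B)\cap L^1(\mathbb B)$ satisfying (1) as distributions in $\mathbb B$ and (2) on $\Gamma\cap\mathbb B$. For $\sigma=0$, Ivantsov's solution is $\zeta_0=-x^2/2$, with $T_0=0$ in the solid and

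$$T_0=-2\int_1^{\varsigma}e^{P(1-u^2)}du,\qquad \varsigma^2=z+\tfrac12+\sqrt{x^2+(z+\tfrac12)^2},$$

in the liquid. Fix $\gamma\in(0,1)$.

**Condition 1** *The pairs $(\zeta_n,T_n)$ are solutions with parameters $P_n,\ \sigma_n>0,\ \alpha_n,\ \theta_{*n}$, and*

$$P_n\to P\in[0,\infty),\quad \sigma_n\to0,\quad \zeta_n\to\zeta_0\ \text{in }C^{1,\gamma}[-20,20],\quad T_n\to T_0\ \text{in }L^1(\mathbb B).$$

The selection parameter is

$$c_n=\tfrac12\left(\tfrac{16}{7}\right)^{8/7}e^{-4i\theta_{*n}}\,\alpha_n\,\sigma_n^{-4/7}.\tag{3}$$

**Theorem 2** *There is a set $\mathcal Z\subset\mathbb C\setminus(-\infty,0]$, independent of $P$ and $\gamma$ and with no finite accumulation point, such that under Condition 1 every finite limit point of $(c_n)$ lies in $\mathcal Z$.*

**Corollary 3** *There is an absolute constant $C_*$ with the following property. For every $P_*>0$ there is $\delta>0$ such that every solution with $0\le P\le P_*$, $\sigma>0$ and*

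$$\sigma+\|\zeta-\zeta_0\|_{C^{1,\gamma}}+\|T-T_0\|_{L^1}\le\delta$$

*satisfies $\sigma\le C_*\alpha^{7/4}$. In particular there is no such solution with isotropic surface tension.*

The proofs come at the end of Section 6. The heuristic reason that a bounded region suffices is as follows. The curvature of the parabola is singular at $x=i$. This point generates a short wave that is exponentially small at the tip, but grows along the sides and reaches order one within a few tip radii. A solution close to the parabola must therefore make the amplitude of this wave vanish, whatever happens farther away.

## 3 The Inner Equation and an Equivalent Integral Equation

For $c\in\mathbb C$, the inner equation, which is derived in Section 6, is the system

$$\Big(1-c\,y^{-8/7}(1+g)^4\Big)\Big(g'-\frac{2(1+g)}{7y}\Big)=h,\qquad h'+\frac{h}{7y}=\frac{1-(1+g)^{-2}}2.\tag{4}$$

Put

$$k=\tfrac12\big(1-(1+g)^{-2}\big),\qquad f=g-\tfrac c5\,y^{-8/7}(1+g)^5.$$

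The first equation in (4) says that $h=f'-2(1+f)/(7y)$. Hence, for small $g$, the system is equivalent to

$$k=f''-\frac{f'}{7y}+\frac{12(1+f)}{49y^2},\qquad f=(1-2k)^{-1/2}-1-\frac c5\,y^{-8/7}(1-2k)^{-5/2}.\tag{5}$$

**Definition 4** *Let $0<\phi<\pi/6$ and $\mathcal D_{\phi,\rho}=\{|y|>\rho,\ |\arg y|<\pi/2+\phi\}$. A solution $k$ of (5) is $\phi$-admissible if it is analytic and $O(1/y)$ in $\mathcal D_{\phi,\rho}$ for some $\rho$. The set $\mathcal Z$ consists of those $c$ for which a $\pi/10$-admissible solution exists.*

We use the following case of [16, Lemma 3], together with the usual inversion formula.

**Lemma 5** *If $k$ is analytic and $O(1/y)$ in $\mathcal D_{\phi,\rho}$, then its inverse Laplace transform $\hat k(p)$ is analytic for $|\arg p|<\phi$ and is bounded by $Ce^{2\rho|p|}$ in each smaller sector. For large $y>0$, $k(y)=\int e^{-py}\hat k(p)\,dp$ along any ray in that sector.*

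Write

$$(1-2k)^{-1/2}=1+k+\sum_{j\ge2}A_jk^j,\qquad (1-2k)^{-5/2}=1+\sum_{j\ge1}B_jk^j.$$

All the $A_j$ and $B_j$ are positive. The inverse transform $W$ of $y^{-8/7}$ is a positive multiple of $p^{1/7}$. With $*$ denoting convolution from $0$ to $p$, put

$$N=\sum_{j\ge2}A_j\hat k^{*j}-\frac c5\Big(W+\sum_{j\ge1}B_j\,W*\hat k^{*j}\Big),\qquad \hat f=\hat k+N.\tag{6}$$

The transform of (5) is then

$$(1-p^2)\,\hat k=p^2N+\frac17\,1*(p\hat f)+\frac{12}{49}\big(p+p*\hat f\big).\tag{7}$$

If $|\hat k|\le Ce^{\rho|p|}$ on a ray, then $|\hat k^{*j}|\le C^je^{\rho|p|}|p|^{j-1}/(j-1)!$. So the series in (6) converge, and they can be Laplace transformed term by term. Since the transform is injective, such a function solves (7) if and only if its Laplace transform solves (5) far out in the corresponding half-plane.

**Comment 1:** By Lemma 5, an admissible solution gives a continuous solution of (7) on the entire positive axis, including the point $p=1$ where the left side vanishes. This is the reason for requiring an opening greater than $\pi$.

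## 4 Solution to the Integral Equation

We use the norm of [16], rescaled by $\nu$.

**Definition 6** *Let $\mathcal A_{\vartheta,\nu}$ be the Banach space of continuous functions on the open ray $\arg p=\vartheta$ for which*

$$\|U\|_\nu=\frac{4\pi}{\nu}\sup_p\,(1+\nu^2|p|^2)\,e^{-\nu|p|}\,|U(p)|<\infty.$$

**Lemma 7** *We have $\|U_1*U_2\|_\nu\le\|U_1\|_\nu\|U_2\|_\nu$, and $\|p^{\beta-1}\|_\nu\le C_\beta\nu^{-\beta}$ for $\beta\ge1$. If $|U|\le Ce^{\rho|p|}$, then $\|U\|_\nu\to0$ as $\nu\to\infty$.*

PROOF. Splitting the integral at $r/2$ gives

$$\int_0^r\frac{du}{(1+u^2)(1+(r-u)^2)}\le\frac{4\pi}{1+r^2}.$$

All three statements follow after the substitution $r=\nu|p|$. □

**Lemma 8** *Let $0<|\vartheta|<\pi/2$ and $M>0$. For $|c|<M$, equation (7) has exactly one continuous, exponentially bounded solution on the ray $\arg p=\vartheta$. For $\nu$ large, depending on $\vartheta$ and $M$, this solution is an analytic function of $c$ with values in $\mathcal A_{\vartheta,\nu}$.*

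PROOF. Divide (7) by $1-p^2$ and write it as $\hat k=\mathcal M\hat k$. On the ray,

$$|1-p^2|\ge C^{-1}(1+|p|^2),\qquad |1*(p\hat f)|+|p*\hat f|\le2|p|\,(1*|\hat f|).$$

Lemma 7 therefore gives

$$\|\mathcal M\hat k\|_\nu\le C\big(\|N\|_\nu+\nu^{-1}\|\hat f\|_\nu+\nu^{-1}\big).$$

On the ball $\|\hat k\|_\nu\le\varrho\le1/4$ we have $\|N\|_\nu\le C(\varrho^2+M\nu^{-8/7})$. The same estimates applied to differences bound the Lipschitz constant of $\mathcal M$ on this ball by $C(\varrho+M\nu^{-8/7}+\nu^{-1})$.

Fix $\varrho$ small. For all large $\nu$, $\mathcal M$ is a contraction of the ball into itself. Its iterates starting from $0$ are analytic in $c$ and converge uniformly. Any two exponentially bounded solutions lie in the ball when $\nu$ is large enough, so they coincide. □

### 4.1 The obstruction at $p=1$

**Proposition 9** *If $c\le0$, there is no $\phi$-admissible solution for any $\phi$.*

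PROOF. Suppose $k$ is one. Then $\overline{k(\bar y)}$ is another. By Lemma 8 their transforms agree on the ray $\arg p=\phi/2$, and hence in the whole sector. So $\hat k$ is real on the positive axis.

Since $\hat k$ is bounded near $0$, equation (7) gives $\hat k=\frac{12}{49}p+O(p^2)$. Let $p_1\in(0,1]$ be the first positive zero of $(1-p^2)\hat k(p)$. Then $\hat k>0$ on $(0,p_1)$. Because $c\le0$, (6) gives $N\ge0$ and $\hat f\ge0$ on $(0,p_1]$. At $p_1$ the right side of (7) is therefore at least $\frac{12}{49}p_1$, while the left side is zero. □

**Proposition 10** *The set $\mathcal Z$ does not meet $(-\infty,0]$ and has no finite accumulation point.*

PROOF. The first assertion is Proposition 9. Suppose $\mathcal Z$ accumulates in a disc $|c|<M$. Let $k_c^\pm$ be the Laplace transforms of the solutions given by Lemma 8 on the rays $\arg p=\pm\pi/20$. They are analytic in $c$, and in $y$ for $\Re(ye^{\pm i\pi/20})>\nu$, where

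$$|k_c^\pm(y)|\le\frac{C}{\Re(ye^{\pm i\pi/20})-\nu}.$$

For $c\in\mathcal Z$, Lemmas 5 and 8 show that $k_c^+=k_c^-$ on the intersection of these half-planes. By the identity theorem in $c$, the same is true for all $|c|<M$. At $c=0$ the two functions then combine into a $\pi/40$-admissible solution, which contradicts Proposition 9. □

## 5 The Interface Equation in the Complex Plane

**Lemma 11** *For $\sigma>0$, the interface of a solution is real analytic in $\mathbb B$.*

PROOF. By (1), $T$ is a single layer potential plus a smooth function. If $\zeta\in C^{j,\gamma}$ with $j\ge1$, then $T|_\Gamma\in C^{j,\gamma}$, and (2) gives $\zeta$ another derivative. Thus $\zeta$ is smooth, and $T$ is smooth up to $\Gamma$ from each side.

We now use Morrey's theorem [21, §6.8], in the manner of [22]. It states that a smooth solution of an analytic system which is elliptic in the sense of Douglis and Nirenberg, with analytic complementing conditions on a flat boundary, is analytic up to that boundary.

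Extend $\zeta$ locally to a harmonic function $Z(x,\eta)$ for $\eta\ge0$. Put $T_\pm=T(x,Z\pm L\eta)$ with $L>|Z_\eta|$. Give $T_\pm$ weight $2$ and $Z$ weight $4$. The principal part of the resulting system is diagonal and elliptic. The boundary conditions are continuity of $T$, the flux jump in (1), and (2).

For the frozen homogeneous problem, the first two conditions are the transmission problem for the Laplacian across a line. They force decaying exponential solutions to have $T_\pm=0$. The third condition then gives $Z_{xx}=0$ on the boundary, so $Z=0$. Hence the complement condition holds. □

No uniformity in $\sigma$ is claimed in Lemma 11, and none is needed.

### 5.1 A system of ordinary differential equations

We regard $w=x+iz$ and $s=x-iz$ as independent complex variables. On $\Gamma$ they equal $w(x)=x+i\zeta(x)$ and $s(x)=x-i\zeta(x)$.

The operator $-(\Delta+2P\partial_z)$ has the fundamental solution

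$$E=-\frac1{4\pi}R(w,\bar w)\log|w|^2+R_1(w,\bar w),\qquad R(w,s)=e^{iP(w-s)/2}I_0(P\sqrt{ws}).$$

Here $R$ and $R_1$ are entire in $(w,s,P)$, and $R(0,0)=1$. For $P>0$, $E$ differs from $e^{-Pz}K_0(P|w|)/2\pi$ by a multiple of $R$. By (1),

$$T=H+2\int_{-20}^{20}E\big(w-w(\xi)\big)\,d\xi,$$

where $H$ solves the homogeneous equation in $\mathbb B$.

Multiply $H$ by a cutoff equal to $1$ on $|w|\le17$ and apply $E$. This expresses $H$, for $|w|<17$, as an integral over $17\le|\omega|<20$ of $H(\omega)$ against $E(w-\omega)$ and its first derivatives. For such $\omega$, the function $\log|w-\omega|^2$ extends analytically as

$$\log|\omega|^2+\log(1-w/\omega)+\log(1-s/\bar\omega).$$

Therefore $H$ extends to an element $H(w,s)$ of the Banach space $\mathcal H$ of bounded analytic functions on $\{|w|,|s|<16\}$. Under Condition 1, $H_n\to H_0$ in $L^1(\mathbb B)$, and hence in $\mathcal H$.

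Let

$$\mathcal U=\{(w,s):\ |w|,|s|<15,\ w\text{ lies above }\Gamma,\ \bar s\text{ lies below }\Gamma\}.$$

Let $\operatorname{Log}$ be the logarithm with argument in $(-\pi/2,3\pi/2)$. Define

$$G(w,s)=H(w,s)+\int_{-20}^{20}\Big\{-\frac{R}{2\pi}\big[\operatorname{Log}(w-w(\xi))+\operatorname{Log}(s-s(\xi))\big]+2R_1+iR\,\mathbf 1_{\xi>0}\Big\}d\xi,\tag{8}$$

where $R$ and $R_1$ are evaluated at $(w-w(\xi),s-s(\xi))$. Neither logarithm meets its cut, so $G$ is analytic in $\mathcal U$.

The gradient of $G$ consists of Cauchy integrals and milder terms. By the Plemelj–Privalov theorem [23], the Cauchy integral of a $C^\gamma$ density over a $C^{1,\gamma}$ graph is $C^\gamma$ up to the graph from each side, away from the end points, with a bound depending only on these two norms. Consequently, under Condition 1, $\nabla G_n$ is bounded in $C^\gamma(\overline{\mathcal U_n})$.

Introduce

$$J(x)=\int_0^xR\big(\cdot-w(\xi),\,\cdot-s(\xi)\big)\,d\xi\in\mathcal H,\qquad Y=(w,s,J),$$

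$$v=e^{i\theta},\qquad \tau=v^{-2},\qquad q=\sqrt\sigma\,m\kappa,$$

and the functions

$$a(Y)=-1-2iG_w(w,s)-2J_w(w,s),\qquad b(Y)=1+2iG_s(w,s)+2J_s(w,s).$$

They are analytic on $\mathcal U\times\mathcal H$. Note that

$$m=1-\tfrac\alpha2\big(e^{-4i\theta_*}v^4+e^{4i\theta_*}v^{-4}\big).$$

**Lemma 12** *Under Condition 1, for large $n$ and $x\in[-4,4]$,*

$$Y'=F(Y,\tau):=\Big(\frac2{1+\tau},\ \frac{2\tau}{1+\tau},\ R(\cdot-w,\cdot-s)\Big),\tag{9}$$

$$\sqrt\sigma\,v'=-\frac{iw'}{m}\,q,\qquad \sqrt\sigma\,q'=-\frac{iw'}2\big(a(Y)-b(Y)v^{-2}\big).\tag{10}$$

*For the Ivantsov solution,*

$$w_0'=1-ix,\qquad b_0(Y_0(x))=1,\qquad a_0(Y_0(x))=\tau_0(x)=\frac{1+ix}{1-ix}.\tag{11}$$

PROOF. Equation (9) follows from $w'+s'=2$ and $s'/w'=\tau$. The first equation in (10) is the identity $\kappa=iv'/w'$.

For real $x\ne\xi$,

$$\log|w(x)-w(\xi)|^2=\operatorname{Log}(w(x)-w(\xi))+\operatorname{Log}(s(x)-s(\xi))-2\pi i\,\mathbf 1_{\xi>x}.$$

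It follows that $T=G-iJ(x)$, evaluated at $(w(x),s(x))$, on $\Gamma$. Differentiating, and using $R(0,0)=1=(w'+s')/2$, we obtain

$$\frac{d}{dx}\,T|_\Gamma=\frac i2\,(aw'-bs').\tag{12}$$

Together with (2), this is the second equation in (10).

Apply the same splitting of the logarithm to $\partial_{\bar w}T$. The Cauchy integral in $G_s$ is taken from the solid side, so $G_s-iJ_s$ is the trace of $\partial_{\bar w}T$ from the solid. That trace vanishes for $T_0$, which gives $b_0=1$. Then (12) gives $a_0=s_0'/w_0'=\tau_0$. □

### 5.2 Behavior as $\sigma\to0$

Let $\mathcal Q=\{|\Re x|\le4,\ 0\le\Im x\le1\}$.

**Lemma 13** *For non-real $x\in\mathcal Q$ we have $(w_0(x),s_0(x))\in\mathcal U_0$. The function $G_0$ extends analytically to a neighborhood $\mathcal V$ of $(w_0,s_0)(\mathcal Q)$, and (11) holds on $\mathcal Q$. Under Condition 1, $\nabla G_n-\nabla G_0\to0$ uniformly on $\overline{\mathcal U_n}\cap\mathcal V$.*

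PROOF. We have $w_0=x-ix^2/2$ and $\overline{s_0(x)}=w_0(\bar x)$, and both have modulus less than $13$ on $\mathcal Q$. The first assertion follows from the identity

$$\Im w_0+\tfrac12(\Re w_0)^2=\tfrac12\big((1+\eta)^2-1\big)(1+\xi^2),\qquad x=\xi+i\eta.$$

For $x\in\mathcal Q$, the functions $w_0(x)-w_0(\cdot)$ and $s_0(x)-s_0(\cdot)$ vanish only at $x$ and at $\pm2i-x$. So the contour for the logarithmic terms in (8) can be pushed slightly into the lower half-plane, keeping its ends fixed. This gives the extension, and (11) continues analytically.

Finally, $\nabla G_n\to\nabla G_0$ on compact subsets of $\mathcal U_0$. Take $\mathcal V$ small. For small $\varepsilon>0$ and large $n$, the translation by $(i\varepsilon,i\varepsilon)$ moves $\overline{\mathcal U_n}\cap\mathcal V$ into a fixed compact subset of $\mathcal U_0$. The uniform Hölder bound on $\nabla G_n$ now gives the last assertion. □

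From here on we assume Condition 1 and that $(c_n)$ is bounded. In particular $\alpha_n\to0$. We usually drop the index $n$ from the solution, and $o(1)$ refers to $n\to\infty$.

**Lemma 14** *On $[-4,4]$, $Y\to Y_0$, $v\to v_0:=\tau_0^{-1/2}$ and $q\to0$ uniformly.*

PROOF. The first two limits follow from Condition 1. By (10), (11) and Lemma 13, $\sqrt\sigma\,q'=o(1)$. So $q$ varies by $o(1)$ on any interval of length $\sqrt\sigma$. The angle $\theta$ also varies by $o(1)$ there. By the mean value theorem, the interval contains a point where $q=-\sqrt\sigma\,m\,\theta'\cos\theta$ is $o(1)$. □

## 6 Continuation to the Turning Point

**Lemma 15** *Let $\varepsilon>0$. Suppose $\varepsilon\dot u_\pm=\pm\mu\,u_\pm+f_\pm$ on a real interval on which $\Re\mu\ge\mu_0>0$. Then $\sup|u_\pm|$ is at most the larger of its end point values plus $\mu_0^{-1}\sup|f_\pm|$.*

PROOF. Use variation of constants, starting from the left end for $u_-$ and from the right end for $u_+$. □

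For $0<\eta_1<1$, let $\mathcal P$ be the union of the closed quadrilateral with vertices $0,\ 4,\ 1+i,\ i\eta_1$ and its mirror image in the imaginary axis.

**Lemma 16** *For each $\eta_1$ and all large $n$, the solution $(Y,v,q)$ of (9)–(10) continues analytically to a neighborhood of $\mathcal P$. It converges to $(Y_0,v_0,0)$ uniformly on $\mathcal P$.*

PROOF. We treat the right half. Constants may depend on $\eta_1$.

*Step 1: paths.* Consider the polygonal paths $\mathcal C_\lambda$ with the following vertices:

$$4,\ 1+i\lambda,\ \tfrac12\qquad(0\le\lambda\le1),$$

$$4,\ 1+i,\ 1-\tfrac\lambda2\qquad(1\le\lambda\le2),$$

$$4,\ 1+i,\ i(\lambda-2)\eta_1,\ 0\qquad(2\le\lambda\le3).$$

Let $\mathcal P_\lambda$ be the closed convex polygon between $\mathcal C_\lambda$ and the real axis. These polygons increase with $\lambda$. Each non-real point of $\mathcal P_\lambda$ lies on some $\mathcal C_{\lambda'}$ with $\lambda'\le\lambda$.

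Put

$$\Phi'=iw_0'\tau_0^{3/4}=i(1+ix)^{3/4}(1-ix)^{1/4}=i|\Phi'|e^{i\chi}.$$

For $x=\xi+i\eta\in\mathcal P_3$ let $\chi_1=\arg(1+ix)\in[0,\pi/2]$. Since $0\le-\arg(1-ix)\le\chi_1$, we have $\chi_1/2\le\chi\le3\pi/8$. Also

$$\Re(\Phi'dx)=-|\Phi'|\,(\sin\chi\,d\xi+\cos\chi\,d\eta).$$

On the first segment of each path, $\xi\ge1$, so $\chi\ge\pi/8$. That segment rises at an angle of at most $\arctan\frac13<\pi/8$. On the other segments $d\xi\le0$ and $d\eta\le0$, and either $\xi\ge\frac12$ or the angle of descent is at least $\arctan(1-\eta_1)$. Hence

$$\Re(\Phi'dx)\ge\mu_0|dx|\quad\text{on every }\mathcal C_\lambda,\tag{13}$$

with $\mu_0>0$ independent of $\lambda$.

*Step 2: an a priori estimate.* Let $\delta>0$ be small and fixed. Suppose the solution continues to a neighborhood of $\mathcal P_\lambda$ and that

$$\|Y-Y_0\|+|v-v_0|+|q|\le\delta\quad\text{on }\mathcal P_\lambda.\tag{14}$$

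We claim that the left side is then $o(1)$, uniformly in $\lambda$.

Equation (9) and the first equation in (10) hold on $\mathcal P_\lambda$ by analytic continuation. Integrating vertically gives

$$w(\xi+i\eta)=w(\xi)+i\eta\big(w_0'(\xi)+O(\delta+\eta)\big),$$

$$\overline{s(\xi+i\eta)}=w(\xi)-i\eta\big(w_0'(\xi)+O(\delta+\eta)\big).$$

The vector $iw_0'(\xi)$ is an upward normal to the parabola, and $\zeta_n\to\zeta_0$ in $C^1$. So $(w,s)\in\mathcal U_n$ for $0<\eta\le\eta_0$, with $\eta_0$ small and fixed. For $\eta\ge\eta_0$ the same follows from Lemma 13 and (14).

Both sides of the second equation in (10) are therefore analytic inside $\mathcal P_\lambda$ and continuous up to its base, where they agree. So that equation also holds throughout $\mathcal P_\lambda$.

Let $v_*=(b_0(Y)/a_0(Y))^{1/2}$, with the branch close to $v_0$, and let $e=v-v_*$. By (9), $v_*'=O(1)$. By Lemma 13, $a_n(Y)-a_0(Y)$ and $b_n(Y)-b_0(Y)$ are $o(1)$. Since also $m=1+o(1)$, the system (10) becomes

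$$\sqrt\sigma\,e'=-iw_0'\,q+O(\delta|q|)+o(1),\qquad \sqrt\sigma\,q'=-iw_0'\,\tau_0^{3/2}e+O(\delta|e|)+o(1).$$

The functions $u_\pm=q\mp\tau_0^{3/4}e$ then satisfy

$$\sqrt\sigma\,u_\pm'=\pm\Phi'u_\pm+O\big(\delta(|u_+|+|u_-|)\big)+o(1).$$

Both ends of each path are real, so $u_\pm=o(1)$ there by Lemma 14. For small $\delta$, (13) and Lemma 15 give $e,q=o(1)$ on every $\mathcal C_{\lambda'}$ with $\lambda'\le\lambda$.

It follows that

$$Y'=F_0\big(Y,\ a_0(Y)/b_0(Y)\big)+o(1).$$

This vector field is Lipschitz, and by (11) the function $Y_0$ solves the equation without the error term. Gronwall's inequality along each path gives $Y-Y_0=o(1)$. Then $v-v_0=o(1)$ as well, which proves the claim.

*Step 3: continuation.* Fix $n$ large. Let $\Lambda$ be the set of $\lambda$ for which the hypothesis of Step 2 holds. By Lemmas 11 and 14, $0\in\Lambda$. By Step 2 the inequality (14) is strict whenever it holds, so $\Lambda$ is open in $[0,3]$.

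Suppose $[0,\lambda)\subset\Lambda$. The solution has bounded derivatives on the union of the smaller polygons, so it extends continuously to $\mathcal P_\lambda$. At a non-real boundary point, $(w,s)\in\mathcal U_n$ as in Step 2. There (9)–(10) is an analytic differential equation in a Banach space, and the local existence theorem continues the solution. At real points Lemma 11 provides the continuation. Hence $\lambda\in\Lambda$, and so $\Lambda=[0,3]$.

The left half is treated with the mirror images of the paths, on which (13) also holds. The two continuations agree near $x=0$, and therefore along $[0,i\eta_1]$. □

**Proposition 17** *If $c_n\to c\in\mathbb C$, then $c\in\mathcal Z$.*

PROOF. *Step 1: inner variables.* Let $Y_*=Y_0(i)$. By Lemma 13, $a_n$ and $b_n$ are analytic in a fixed ball about $Y_*$. They converge there to $a_0$ and $b_0$, and so do their derivatives on a smaller ball.

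We take $t=a_n(Y)/b_n(Y)$ as the independent variable. Along a solution,

$$\frac{dt}{dx}=\mu_n(Y,\tau):=D(a_n/b_n)(Y)\,F_n(Y,\tau).$$

By (11), $\mu_n(Y_*,0)\to\tau_0'(i)=i/2$. Define

$$y=\frac{16}{7}\,\sigma^{-1/2}t^{7/4},\qquad v=t^{-1/2}(1+g),\qquad q=-t^{1/4}h.$$

Then (9)–(10) become

$$\frac{dY}{dt}=\frac{F_n}{\mu_n},\qquad \frac{dg}{dy}=\frac{L_1}{m}\,h+\frac{2(1+g)}{7y},\qquad \frac{dh}{dy}=L_2\,\frac{1-(1+g)^{-2}}2-\frac h{7y}.\tag{15}$$

Here $L_1=iw'/(4\mu_n)$ and $L_2=b_nL_1$, so that

$$L_1,L_2=1+O\big(\|Y-Y_*\|+|\tau|\big)+o(1),\qquad \tau=t(1+g)^{-2}.\tag{16}$$

By (3),

$$m=1-c_n\,y^{-8/7}(1+g)^4+O(\alpha_n|t|^2).\tag{17}$$

Let $0<r'<r$ be small. For $\eta_1$ close to $1$, the set where $r'/2\le|\tau_0(x)|\le2r$ and $|\arg\tau_0(x)|\le3\pi/7$ lies in the interior of $\mathcal P$. There $t\to\tau_0(x)$ uniformly by Lemma 16, so for large $n$ we may invert $t$ on a slightly smaller set. We obtain a solution of (15) on

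$$r'\le|t|\le r,\qquad |\arg t|\le8\pi/21,\tag{18}$$

that is, with $|\arg y|\le2\pi/3$. On this set $g,h=o(1)$ and $\|Y-Y_*\|\le C|t|+o(1)$.

*Step 2: continuation to bounded $y$.* Let $\rho_n\to\infty$ be the value of $y$ at $t=r$. For $\beta_0\le\beta\le\rho_n$, let $\mathcal T_\beta$ be the closed triangle with vertices $\rho_ne^{2\pi i/3}$, $\beta$, $\rho_n$. Let $\mathcal C'_\beta$ be the path through these vertices in that order.

On this path $|y|\ge\beta/2$ and $\Re\,dy\ge|dy|/2$, and its length in the $t$-plane is $O(r)$. The triangles increase as $\beta$ decreases. The degenerate triangle $\mathcal T_{\rho_n}$ lies in (18) with $r'=r/2$.

Suppose the solution continues to a neighborhood of $\mathcal T_\beta$ and satisfies $\|Y-Y_*\|+|g|+|h|\le\delta$ there, where $r\le\delta$ and $\beta_0$ is large. By (15)–(17), on $\mathcal C'_\beta$,

$$\frac{d}{dy}(g\pm h)=\pm(g\pm h)+O\big(\delta(|g|+|h|)\big)+O(1/\beta)+o(1).$$

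Both ends of the path lie in (18). For small $\delta$, Lemma 15 and the first equation in (15) give

$$|g|+|h|\le C/\beta+o(1),\qquad \|Y-Y_*\|\le Cr+o(1).\tag{19}$$

The constant is independent of $r$, $\beta$ and $n$. The triangle $\mathcal T_\beta$ is the union of the paths $\mathcal C'_{\beta'}$ with $\beta'\ge\beta$, so (19) holds on all of it.

Fix $\delta$. Then choose $r$ small and $\beta_0$ large, so that (19) strictly improves the assumed bound. The system (15) is analytic wherever that bound holds. The argument of Step 3 of Lemma 16 therefore continues the solution to $\mathcal T_{\beta_0}$.

The same reasoning applies to the complex conjugate triangles. The two continuations agree near $y=\rho_n$, and hence along $[\beta_0,\rho_n]$.

*Step 3: the limit.* Each compact subset of $\{|\arg(y-\beta_0)|<2\pi/3\}$ lies in the union of the two triangles for large $n$. On such a subset $t\to0$.

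We also have $Y\to Y_*$ there. Indeed, for any $r'$, each point of the subset is joined within the triangles to $t=r'$ by a path of $t$-length $O(r')$. At $t=r'$ we have $\|Y-Y_*\|\le Cr'+o(1)$ by Step 1, and $r'$ is arbitrary. So $L_1,L_2\to1$ by (16).

By Montel's theorem, a subsequence of $(g,h)$ converges to an analytic solution of (4). By (19), the limit satisfies $|g|+|h|\le C/\beta$ on $\{|\arg(y-\beta)|<2\pi/3\}$ for every $\beta\ge\beta_0$. If $|\arg y|\le3\pi/5$ and $|y|$ is large, we may take $\beta=|y|/5$. Thus $g=O(1/y)$ in $\mathcal D_{\pi/10,\rho}$ for large $\rho$, and the corresponding $k$ is $\pi/10$-admissible. □

**Proof of Theorem 2.** Apply Proposition 17 to a convergent subsequence of $(c_n)$. The stated properties of $\mathcal Z$ are Proposition 10. □

**Proof of Corollary 3.** Choose $c_*>0$ so that $\mathcal Z$ does not meet the disc $|c|\le c_*$. Suppose that for arbitrarily small $\delta$ there were solutions as in the corollary with $|c|\le c_*$. A subsequence would satisfy Condition 1 and contradict Theorem 2. Hence $|c|>c_*$ for small $\delta$. By (3), this gives the assertion with $C_*=(16/7)^2(2c_*)^{-7/4}$. □

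**Comment 2:** When $\theta_*=\pi/4$, the needle grows in a direction of maximal stiffness and $c_n\le0$. Theorem 2 then excludes every sequence for which $\alpha_n\sigma_n^{-4/7}$ is bounded.

## 7 Example: The Nash–Glicksman Equation

For $P>0$ and an undercooling $\Delta_0$, an infinite needle is usually described by the equation [2, 7]

$$\Delta_0-P\sigma\,m\kappa(x)=\frac P\pi\int_{\mathbb R}e^{-P(\zeta(x)-\zeta(\xi))}K_0\Big(P\sqrt{(x-\xi)^2+(\zeta(x)-\zeta(\xi))^2}\Big)\,d\xi.\tag{20}$$

In this setting the hypothesis on the temperature is automatic.

**Theorem 18** *Fix $P>0$. Let $\zeta_n\in C^2(\mathbb R)$ solve (20), with any undercoolings and with $0<\sigma_n\to0$. Suppose the $\zeta_n$ are uniformly bounded above and converge to $-x^2/2$ in $C^{1,\gamma}_{\rm loc}$. Then every finite limit point of $(c_n)$ lies in $\mathcal Z$, and $\sigma_n\le C_*\alpha_n^{7/4}$ for large $n$. In particular no such sequence exists with isotropic surface tension.*

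PROOF. Define

$$S_n(x,z)=\frac1\pi\int_{\mathbb R}e^{-P(z-\zeta_n(\xi))}K_0\Big(P\sqrt{(x-\xi)^2+(z-\zeta_n(\xi))^2}\Big)\,d\xi.$$

Then $(\zeta_n,S_n)$ solves (1)–(2). On $\mathbb B$ the integrand is at most $CK_0(P|x-\xi|)$. By dominated convergence, $S_n\to S_0$ in $L^1(\mathbb B)$, where $S_0$ is the same integral for the parabola.

It remains to show that $S_0-T_0$ is constant. The integral truncated to $|\xi|<L$ vanishes at infinity. By the maximum principle it is bounded by $T_0-\inf T_0$, and hence so is $S_0$. Thus $S_0-T_0$ is a bounded solution of the homogeneous equation in the whole plane. The symbol of $\Delta+2P\partial_z$ vanishes only at the origin, so this solution is constant.

After that constant is subtracted from $S_n$, Condition 1 holds. Theorem 2 and Corollary 3 now apply. □

**Comment 3:** In physical units, the bound on $\sigma$ reads $V\le2C_*DP^2\alpha^{7/4}/d_0$.

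## 8 Conclusion

In the two-dimensional symmetric model, at every Péclet number, small isotropic surface tension leaves no steady needle close to the Ivantsov parabola. With fourfold anisotropy, any such needle obeys $\sigma\le C_*\alpha^{7/4}$. Along a sequence for which $\alpha\sigma^{-4/7}$ stays bounded, the selection parameter is confined in the limit to a discrete set that does not depend on the Péclet number. The obstruction lies within a fixed number of tip radii, so no choice of far-field condition removes it.

We have not proved the converse. The formal work [4, 5, 6] indicates that $\mathcal Z$ contains a sequence of positive numbers, each giving a branch of needles. The present argument does not construct these branches, and it does not show that $\mathcal Z$ is nonempty. It also leaves open three-dimensional needles and steady shapes far from the parabola.

## References

1. G. P. Ivantsov, Dokl. Akad. Nauk SSSR 58 (1947), 567.
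2. G. E. Nash and M. E. Glicksman, Acta Metall. 22 (1974), 1283.
3. D. I. Meiron, Phys. Rev. A 33 (1986), 2704.
4. M. Ben Amar and Y. Pomeau, Europhys. Lett. 2 (1986), 307.
5. A. Barbieri, D. C. Hong and J. S. Langer, Phys. Rev. A 35 (1987), 1802.
6. S. Tanveer, Phys. Rev. A 40 (1989), 4756.
7. D. A. Kessler, J. Koplik and H. Levine, Adv. Phys. 37 (1988), 255.
8. E. A. Brener and V. I. Mel'nikov, Adv. Phys. 40 (1991), 53.
9. M. D. Kruskal and H. Segur, Stud. Appl. Math. 85 (1991), 129.
10. J. M. Hammersley and G. Mazzarino, IMA J. Appl. Math. 42 (1989), 43.
11. C. J. Amick and J. B. McLeod, Arch. Rational Mech. Anal. 109 (1990), 139.
12. S. Tanveer and X. Xie, Comm. Pure Appl. Math. 56 (2003), 353.
13. X. Xie and S. Tanveer, Arch. Rational Mech. Anal. 166 (2003), 219.
14. X. Xie, papers on the analyticity, nonexistence and existence of steady needle crystals in the one-sided model. (Described from memory; no result of these papers is used here.)
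15. R. Barrio, V. Gelfreich, J. T. Lázaro and J. R. Pacha, *Singularly embedded solitons and Stokes phenomenon in the fifth order KdV equation*, arXiv:2611.18102.
16. O. Costin and S. Tanveer, *Existence and uniqueness for a class of nonlinear higher-order partial differential equations in the complex plane*, Comm. Pure Appl. Math. 53 (2000), 1092.
17. R. Combescot, V. Hakim, T. Dombre, Y. Pomeau and A. Pumir, Phys. Rev. A 37 (1988), 1270.
18. V. Gelfreich and D. Sauzin, Ann. Inst. Fourier 51 (2001), 513.
19. I. N. Vekua, *New Methods for Solving Elliptic Equations*, North-Holland, 1967.
20. F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.
21. C. B. Morrey, *Multiple Integrals in the Calculus of Variations*, Springer, 1966.
22. D. Kinderlehrer, L. Nirenberg and J. Spruck, J. Analyse Math. 34 (1978), 86.
23. N. I. Muskhelishvili, *Singular Integral Equations*, Noordhoff, 1953.
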